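# Factors of time changed unipotent flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u_t$ be a unipotent flow on a finite volume quotient $G/\Gamma$. Suppose that its generator lies in a subalgebra $\mathfrak h\cong\mathfrak{sl}_2(\mathbb R)$ for which $\operatorname{Lie}(G)/\mathfrak h$ is a nontrivial irreducible module. We prove that every aperiodic factor of every measurable time change of $u_t$ is either loosely Kronecker or, up to time change and flow translations, an algebraic quotient with finite fibers. The factor is not assumed to be homogeneous. In particular, there is a real analytic flow on a compact manifold which is not loosely Kronecker, although all its proper aperiodic Kakutani factors are.

## 1. Introduction

Ratner's factor theorem for horocycle flows [Ra82] was extended by Witte [Wi], using Ratner's measure classification [Ra91], to all ergodic unipotent flows: every measurable factor is algebraic. The strength of this theorem is that it assumes nothing about the factor. We prove a theorem of the same kind for arbitrary measurable time changes.

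Let $(X,\mu,T_t)$ be an ergodic flow and $\tau\in L^1(\mu)$ a positive function. The **time change** $T^\tau$ is defined by $T^\tau_{\omega(x,t)}x=T_tx$, where $\omega(x,t)=\int_0^t\tau(T_sx)\,ds$. A **Kakutani factor map** is a factor map from a time change of $T$, and it is a **Kakutani equivalence** if it is invertible. A flow is **loosely Kronecker** if it is Kakutani equivalent to an irrational linear flow on $\mathbb T^2$. Loosely Kronecker flows are Kakutani factors of every aperiodic ergodic flow [Ka, ORW], so any factor theorem must allow for them.

Ratner showed that horocycle flows are loosely Kronecker and that their Cartesian squares are not [Ra78, Ra79]. Kanigowski, Vinhage and Wei [KVW] found all loosely Kronecker unipotent flows on semisimple quotients. Lindenstrauss and Wei [LW] proved time change rigidity for the remaining ones. Nguyen and Wei [NW] then proved that Kakutani factor maps between nonsplitting $\mathfrak{sl}_2$-induced flows on general algebraic quotients are affine up to flow translations. Both rigidity theorems assume that the target is already a unipotent flow. Joining theorems for time changes, such as [Ra87, Ta], require the time change to be regular.

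We consider the following flows. Let $G$ be the identity component of a real linear algebraic group, with trivial center and Lie algebra $\mathfrak g$. Let $\Gamma<G$ be a lattice, and let $\mu$ be the Haar probability measure on $X=G/\Gamma$.

**Definition 1.1.** A unipotent flow $u_t=\exp(t\mathbf u)$ on $X$ is **primitive** if $0\ne\mathbf u\in\mathfrak h\cong\mathfrak{sl}_2(\mathbb R)$ for a subalgebra $\mathfrak h$ such that $\mathfrak g/\mathfrak h$ is a nontrivial irreducible $\mathfrak h$-module.

Primitive flows are ergodic by the Mautner phenomenon. For arbitrary lattices, they include:

- products of two horocycle flows, and their analogues for irreducible lattices;
- regular unipotent flows for $\mathfrak g=\mathfrak{sl}_2(\mathbb C)$, $\mathfrak{sl}_3(\mathbb R)$, $\mathfrak{su}(2,1)$, $\mathfrak{sp}_4(\mathbb R)$ and split $\mathfrak g_2$;
- the horocycle flow on the space of affine lattices, where $G=\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$.

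**Theorem 1.2.** *Let $\pi$ be a Kakutani factor map from a primitive unipotent flow $(X,\mu,u_t)$ to any aperiodic flow $(Y,\mu_Y,S_t)$ which is not loosely Kronecker. Then $\pi$ is finite-to-one. Moreover, there are a time change $S'$ of $S$ and a measurable $\sigma:X\to\mathbb R$ such that*
$$\pi'(x)=S'_{\sigma(x)}\pi(x)$$
*is a factor map from the flow $u_t$ itself to $S'$. Consequently $\pi'$ is isomorphic to a projection $G/\Gamma\to F\backslash G/\Lambda$, where $\Lambda\supseteq\Gamma$ is a lattice and $F$ is a finite group of affine maps commuting with the flow.*

Katok [Ka] ordered Kakutani classes by the factor relation, and the loosely Kronecker class is the least one. The next corollary gives a class lying immediately above it. We know of no earlier example.

**Corollary 1.3.** *Let $\Gamma_1,\Gamma_2$ be nonisomorphic maximal lattices in $\mathrm{PSL}_2(\mathbb R)$, for instance the $(2,3,7)$ and $(2,3,8)$ triangle groups. The product of their horocycle flows is not loosely Kronecker. Every Kakutani factor map from it to an aperiodic flow either is invertible or has a loosely Kronecker target.*

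We do not prove Theorem 1.2 for all nonsplitting flows. Irreducibility is essential to our argument in Lemma 6.2, where it excludes intermediate submodules.

### Main difficulties and overview of the arguments

The proofs in [LW, NW] start from a Diophantine property of the target, which an abstract factor need not have. We work instead with the self-joining $\lambda$ of $X$ over $Y$ and its images $\lambda_n$ under the diagonal subgroup of $H=\langle\exp\mathfrak h\rangle$. These are $u_t$-invariant only up to errors along $H\times H$-orbits. The errors tend to zero with no rate, so polynomial divergence can be used only for bounded times.

We measure how concentrated $\lambda_n$ is transversally to the $H$-orbits. If $Y$ is not loosely Kronecker, the concentration is unbounded. The argument then has three steps.

1. A convexity formula for the entropy of Gaussian smoothings shows that, on average, the concentration at a fixed scale does not decrease with $n$. Where it is stationary, $\lambda_n$ is almost $H$-invariant, and near most points it is transversally either uniform or atomic.
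2. An almost $H$-invariant measure cannot be both transversally uniform at one scale and highly concentrated. Hence $\lambda_n$ is transversally atomic at most scales.
3. This forces $\pi$ to be finite-to-one. A multivalued form of the renormalization of [LW] then finishes the proof.

Several ideas come from earlier work. Magnified measures are used as in [Ho], and the derivative formulas for Gaussian smoothing come from information theory [GSV, PP]. That equality of entropies yields extra invariance goes back to [Ra91, MT]. Growth of transversal dimension in the same semisimple groups is studied by projection theorems in [LMWY]. Step 2 ends with a microlocal form of the usual proof of relative property (T) [Bu]. Sections 3.4 and 7.2 adapt arguments of [Ra79, LW].

### Organization of the paper

Section 2 deduces Corollary 1.3. Section 3 contains notation, quoted results and the Basic Lemma. Section 4 proves the convexity formula, and Section 5 carries out Step 2. Section 6 applies both to $\lambda_n$. Section 7 proves Theorem 1.2.

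### Convention

Positive constants $c,C$ may change from line to line. We pass to subsequences without changing notation. A sequence of functions is *bounded in measure* if its distributions are tight.

## 2. Proof of Corollary 1.3

The flow is not loosely Kronecker by [KVW, Corollary 1.2]. Suppose that the target is not loosely Kronecker, and take $\Lambda,F$ from Theorem 1.2. The two projections of $\Lambda$ are lattices containing $\Gamma_1$ and $\Gamma_2$, so $\Lambda=\Gamma$.

An element of $F$ has the form $g\Gamma\mapsto g_0\iota(g)\Gamma$, where $\iota$ is an automorphism with $\iota(\Gamma)=\Gamma$ and $g_0\iota(u_t)g_0^{-1}=u_t$. Since $\Gamma_1\not\cong\Gamma_2$, the automorphism $\iota$ preserves both factors. The outer automorphism of $\mathrm{PSL}_2(\mathbb R)$ exchanges the two nontrivial unipotent classes, so $\iota$ is inner.

Maximal lattices are self-normalizing. Hence our map is a left translation by an element of the centralizer of $u_t$, which is torsion free. Thus $F$ is trivial and $\pi'$ is invertible. The map $\pi$ is bijective on each orbit and induces the same map of orbits as $\pi'$, so it is invertible too. ∎

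## 3. Basic notions and properties of primitive flows

### 3.1. Notation and quoted results

Complete $\mathbf u$ to an $\mathfrak{sl}_2$-triple $\mathbf u,\mathbf a,\bar{\mathbf u}$ in $\mathfrak h$. Let $U=\{u_t\}$, $A=\{a_t\}$ and $\bar U=\{\bar u_t\}$ be the corresponding subgroups, so that $a_su_ta_{-s}=u_{e^{2s}t}$. Put $P=AU$.

Write $\mathfrak g=\mathfrak h\oplus V$ as $H$-modules, with $D=\dim V=q+1$. The weights of $V$ are $q,q-2,\dots,-q$, and $V_0$ denotes its $U$-fixed line. On each $H$-module we use an inner product for which $\mathbf a$ and $\mathbf u+\bar{\mathbf u}$ are symmetric. Let $V(r)$ be the ball of radius $r$ in $V$, and let $\|g\|=\|\operatorname{Ad}g\|$.

The group $G$ is either semisimple without compact factors or equal to $H\ltimes V$. Neither $\mathfrak h$ nor $\operatorname{Lie}(P)\oplus V_0$ contains a nonzero ideal. Hence the normalizers of $H$ and of $U$ contain no nontrivial normal subgroup of $G$. By Furstenberg's lemma, $H$ preserves no nonzero finite measure on the projective space of a nontrivial irreducible module.

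We quote five further facts.

**(F1)** The action of $H$ on $L^2_0(X)$ has a spectral gap [NW, Lemma 5.2].

**(F2)** Let $f\in L^2(X)$. For a.e. $z$, the average of $f(a_nhz)$ over $h$ in a small norm ball about $1\in H$ tends to $\int f\,d\mu$ as $n\to\infty$ in $\mathbb N$ [LW, Corollary 3.15; NW, Proposition 5.1].

**(F3)** The points of $X$ with no representative of norm at most $R$ have measure $O(R^{-c})$. See [KM99, §5]. For $H\ltimes V$, use that $X$ is a torus bundle over a quotient of $H$.

**(F4)** If $\int\tau\,d\mu=1$, then $\omega$ is cohomologous to the cocycle of a function $\tau'$ with $|\tau'-1|\le\frac12$ [Ka, Proposition 2.3; ORW, Theorem 1.4].

**(F5)** For a finite partition $\mathcal P$ of $Y$, put
$$d_R(y,y')=\inf_\varphi\frac1R\int_0^R\Big(\mathbf 1\big[\mathcal P(S_ty)\ne\mathcal P(S_{\varphi(t)}y')\big]+|\varphi'(t)-1|\Big)\,dt,$$
where $\varphi$ runs over increasing piecewise $C^1$ bijections of $[0,R]$. An aperiodic ergodic flow of zero entropy is loosely Kronecker if $d_R\to0$ in $\mu_Y\times\mu_Y$-measure for every $\mathcal P$ [Ra81]; see also [KVW, §2].

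### 3.2. The self-joining

Fix $\pi$ as in Theorem 1.2. The flow $S$ has zero entropy by Abramov's formula. After rescaling $S$ and translating $\pi$ along $S$, we may assume by (F4) that $\int\tau\,d\mu=1$ and $|\tau-1|\le\frac12$.

Choose $x$ with law $\mu$. Then choose $x'$ according to the conditional measure of $\tau\mu$ on $\pi^{-1}\pi(x)$. The law $\lambda$ of $(x,x')$ is invariant under the flow
$$T_t(x,x')=(u_tx,u_{\alpha(t)}x'),\qquad\text{where }\ \omega(x',\alpha(t))=\omega(x,t).$$
Its marginals are $\mu$ and a measure bounded by $3\mu$. The function $\alpha(t)=\alpha(x,x',t)$ is $3$-bi-Lipschitz, and the ergodic theorem gives
$$\alpha(t)/t\to1\quad\text{a.e. as }|t|\to\infty.\tag{3.1}$$

Let $\mathbf X=X\times X$ and $\mathbf H=H\times H$. Elements of $H$ act on $\mathbf X$ through the diagonal subgroup $\Delta H$. For real $n\ge0$, put $\lambda_n=a_{-n}\lambda$.

For $h\in H$ near $1$, there is a Möbius function $m_h$, $C^1$-close to the identity on $[0,2]$, such that
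$$u_{m_h(t)}\,h\,u_{-t}\ \text{ is a small element of }A\bar U\quad(0\le t\le2).\tag{3.2}$$
Conjugation by $a_n$ keeps this element small.

### 3.3. Charts and magnifications

A *chart* of $\mathbf X$ is a local parametrization
$$(\zeta,\mathbf h,v)\mapsto\mathbf h\cdot(\exp(\zeta)z_0,\exp(v)w_0),\qquad \zeta,v\in V,\quad\mathbf h\in\mathbf H.$$
We call $\mathbf h$ the *leaf coordinate*. A change of charts has the form $\zeta'=\zeta'(\zeta)$, $v'=v'(v)$, $\mathbf h'=\mathbf h\,\mathbf c(\zeta,v)$.

A sequence of measures on $\mathbf X$ is *tame* if both marginals are at most $C\mu$ for one constant $C$. Let $\nu=\int\delta_z\otimes\nu_z\,d\mu(z)$ be tame. For $p=(z,w)$, define a measure on $H\times G$ by
$$\nu^p=\int_H\delta_h\otimes\tilde\nu_{hz}\,dh,$$
where the tilde denotes the lift under $g\mapsto gw$. Then $\nu^{gp}=\nu^pg^{-1}$, and Fubini's theorem gives
$$\iint f(p,g)\,d\nu^p(g)\,d\nu(p)=\iint f(gp,g^{-1})\,d\nu^p(g)\,d\nu(p).\tag{3.3}$$
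Suppose that $\nu'\le\nu$, and that $E_1^{-1}$ is covered by $M$ sets $E$ with $EE^{-1}\subseteq E_2$. Then (3.3) gives
$$\int\frac{\nu^p(E_1)}{\nu'^p(E_2)}\,d\nu'(p)=\int\!\!\int_{E_1^{-1}}\frac{d\nu'^p(g)}{\nu'^p(E_2g)}\,d\nu(p)\le M\|\nu\|.\tag{3.4}$$

Let $W=\mathfrak h\oplus\mathfrak h\oplus V$, and let $\mathbb B\subset W$ be a product of small balls. For $0\le l\le k\le\infty$, put
$$\mathrm e_{l,k}(Y_1,Y_2,v)=\big(\exp(e^{-l}Y_1),\ \exp(e^{-l}Y_2)\exp(e^{-k}v)\big)\in H\times G.$$
The *$(l,k)$-magnification* of $\nu$ at $p$ is the pullback by $\mathrm e_{l,k}$ of $\nu^p$ near the identity, taken up to a scalar.

Let $m$ be a random Radon measure on a vector space, taken up to a scalar and with $0$ in its support. It is *Palm* if
$$\mathbb E\int f(m,\mathbf w)\,dm(\mathbf w)=\mathbb E\int f(m-\mathbf w,-\mathbf w)\,dm(\mathbf w)$$
for all $f\ge0$ with $f(cm,\cdot)=f(m,\cdot)/c$. Here $m-\mathbf w$ is the translate of $m$.

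If $l\to\infty$ and $k-l\to\infty$, the group law in the coordinates $\mathrm e_{l,k}$ tends to addition. So by (3.3) and (3.4), the laws of magnifications at a random point are tight, and their limits are Palm.

Two sequences $\nu_j,\nu_j'$ are *$(l_j,k_j)$-close* if, after discarding mass $o(1)$, they can be coupled so that $p'=\mathrm e_{l_j,k_j}(\mathbf w)p$ with $|\mathbf w|=o(1)$. In particular, $(0,\infty)$-close means that coupled points differ by small elements of $\mathbf H$.

**Lemma 3.1.** *Let $\nu_j,\nu_j'$ be tame, and let $l_j\to\infty$ and $k_j-l_j\to\infty$.*

*(a) If $\nu_j$ and $\nu_j'$ are $(l_j,k_j)$-close, their magnifications at coupled points are asymptotically equal in measure.*

*(b) For $\mathbf w\in W$, the sequences $\nu_j$ and $\mathrm e_{l_j,k_j}(\mathbf w)\nu_j$ are $(l_j,k_j)$-close if and only if all limits of the magnifications of $\nu_j$ are a.s. invariant under translation by $\mathbf w$.*

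*Proof.* Cut each chart into boxes on which $\zeta$ is constant, with sides $Re^{-l_j}$ in $\mathbf h$ and $Re^{-k_j}$ in $v$. Place them at random, so that boundaries can be ignored as $R\to\infty$. On a rescaled box, $\mathrm e_{l_j,k_j}(\mathbf w)$ is a translation up to $o(1)$. The magnification at $p$ is the conditional measure of the box, seen from $p$.

Closeness means that, for each fixed $\eta>0$, the masses of the boxes of rescaled side $\eta$ differ by $o(1)$ in total. Equivalently, for most large boxes the two masses have ratio $1+o(1)$ and the two conditional measures are weakly close. Both statements follow. ∎

### 3.4. Basic Lemma

Let $\vartheta(g):\mathfrak h\to V$ be the $V$-component of $\operatorname{Ad}(g)|_{\mathfrak h}$. For small $c_0>0$, let $\mathcal N_k$ be the set of points of $X$ fixed by some $\gamma\ne1$ with $\|\gamma\|\le e^{c_0k}$ and $\|\vartheta(\gamma)\|\le e^{-k/2}$.

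**Lemma 3.2.** *If $c_0$ is small enough, then $\mu(\mathcal N_k)=O(e^{-ck})$.*

*Proof.* By (F3), it suffices to treat points $gg_0\Gamma$, where $g$ lies in a fixed compact semialgebraic neighborhood $\Omega$ of $1$, and $g_0$ is one of $e^{O(c_0k)}$ elements of norm $e^{O(c_0k)}$. Then $\gamma=g\gamma_1g^{-1}$ for one of $e^{O(c_0k)}$ elements $\gamma_1\in g_0\Gamma g_0^{-1}$. Each has norm at most $e^{O(c_0k)}$ and distance at least $e^{-O(c_0k)}$ from $1$.

The continuous semialgebraic function $\gamma_1\mapsto\max_{g\in\Omega}\|\vartheta(g\gamma_1g^{-1})\|$ vanishes only at $1$. By the Łojasiewicz inequality, it is at least $e^{-O(c_0k)}$ at our elements.

The functions $g\mapsto\vartheta(g\gamma_1g^{-1})$ lie in a fixed finite dimensional space of analytic functions. By the sublevel set estimate [KM98, §3], each $\gamma_1$ contributes measure $O(e^{-ck+O(c_0k)})$, with $c$ independent of $c_0$. Now sum over $g_0$ and $\gamma_1$. ∎

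Let $\mathcal B=\{u_ba_s\bar u_r:|b|,|s|,|r|\le1\}$. An element $g=h\exp(v)$ is an *$(n,k)$-collision* for $(x,x')$ if
$$x'=gx,\qquad a_{-n}ha_n\in\mathcal B,\qquad|\operatorname{Ad}(a_{-n})v|\le e^{-k}.$$

**Lemma 3.3 (Basic Lemma).** *For small $\kappa>0$ and large $k$, the following holds with $\mathsf T=e^{\kappa k}$. Let $x_t=u_{\alpha_1(t)}x$ and $x_t'=u_{\alpha_2(t)}x'$, where $\alpha_1,\alpha_2$ are increasing and $10$-bi-Lipschitz. Let $E$ lie in an interval of length $\mathsf Te^{2n}$. For each $t\in E$, suppose that $a_{-n}x_t\notin\mathcal N_k$ and that $g_t=h_t\exp(v_t)$ is an $(n,k)$-collision for $(x_t,x_t')$.*

*(a) For $t,t'\in E$ and $s_i=\alpha_i(t')-\alpha_i(t)$, we have $h_{t'}=u_{s_2}h_tu_{-s_1}$ and $v_{t'}=\operatorname{Ad}(u_{s_1})v_t$.*

*(b) If $|E|\ge\mathsf T^{9/10}e^{2n}$, then each $g_t$ is also an $(n+\frac\kappa4k,\ k+\frac\kappa{10}k)$-collision.*

*Proof.* By conjugating, assume $n=0$. The element $\gamma=g_{t'}^{-1}u_{s_2}g_tu_{-s_1}$ fixes $x_{t'}$. It satisfies $\|\gamma\|\le\mathsf T^C$ and $\|\vartheta(\gamma)\|\le\mathsf T^Ce^{-k}$, so $\gamma=1$. The decomposition $h\exp(v)$ is unique for small $v$, and (a) follows.

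For (b), write $h_t=u_ba_s\bar u_r$. The lower right entry of $u_{s_2}h_tu_{-s_1}$ is $e^{-s}(1-rs_1)$. It is bounded for all $t'\in E$, so $|r|\le C\mathsf T^{-9/10}$.

By the Remez inequality, $|\operatorname{Ad}(u_{s_1})v_t|\le C\mathsf T^{q/10}e^{-k}$ for all $|s_1|\le\mathsf T$. Hence the component of $v_t$ of weight $q-2i$ is at most $C\mathsf T^{q/10-i}e^{-k}$. Conjugation by $a_{-\kappa k/4}$ multiplies this component by $\mathsf T^{-(q-2i)/4}$, multiplies $r$ by $\mathsf T^{1/2}$, and decreases $|b|$. Since $q\ge1$, this proves (b). ∎

Given $(n_0,k_0)$, we write $(n_i,k_i)$ for its iterates under the map in (b), and we put $\mathsf T_i=e^{\kappa k_i}$. Note that $n_i-n_0=\frac52(k_i-k_0)$.

**Corollary 3.4.** *Let $(x_t,x_t')$ be a stationary process whose paths are as in Lemma 3.3, and let $x_0$ have law at most $C\mu$. Suppose that $x_0'\notin P\exp(V_0)x_0$ a.s. Then $(x_0,x_0')$ has an $(n,k)$-collision with probability $O(e^{-ck})$, uniformly in $n$.*

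*Proof.* Start from $(n_0,k_0)=(n,k)$. By Lemma 3.2, we may discard the event that $a_{-n_i}x_0\in\mathcal N_{k_i}$ for some $i$. In what remains, let $E_i$ be the event that one element $g$ is a collision for each of $(n_0,k_0),\dots,(n_i,k_i)$. By (b) and stationarity, $E_i\setminus E_{i+1}$ has probability at most $\mathsf T_i^{-1/10}$.

On $\bigcap_iE_i$ we have $g=h\exp(v)$ with $h\in P$. By (a) and Poincaré recurrence, $\operatorname{Ad}(u_s)v$ is a.s. bounded along an unbounded set of $s$. So $v\in V_0$, and the intersection is null. ∎

## 4. Entropy of scale invariant random measures

**Lemma 4.1.** *Let $W$ be an $H$-module without trivial submodules. Let $m$ be a Palm measure on $W$ whose law is invariant under dilations and under $P$. Then*
$$\chi:=\mathbb E\log\frac{m(a_1\mathbb B)}{m(\mathbb B)}\ge0.$$
*If $\chi=0$, then $m$ is a.s. Haar measure on a submodule. If the law of $m$ is $H$-invariant, then $\chi=0$.*

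*Proof.* Let $Z$ be an independent standard Gaussian vector. Put
$$\mathcal L_m(y)=\log\int e^{\langle y,\mathbf w\rangle-|\mathbf w|^2/2}\,dm(\mathbf w),\qquad\mathsf C=\nabla^2\mathcal L_m(Z),\qquad\Phi(g)=\mathbb E\big[\mathcal L_m(Z)-\mathcal L_{gm}(Z)\big].$$
As in (3.4), $\mathbb E[m(R\mathbb B)/m(\mathbb B)]\le CR^{\dim W}$ for $R\ge1$. So $\mathcal L_m$ is finite, and $\mathcal L_m(Z)-\log m(\mathbb B)$ is integrable.

For a symmetric operator $\mathsf S$, let $\mathsf C_s$ be the matrix $\mathsf C$ of the measure $e^{s\mathsf S}m$. We claim that
$$\frac d{ds}\Phi(e^{s\mathsf S})=\mathbb E\operatorname{tr}(\mathsf S\mathsf C_s),\qquad\frac d{ds}\mathbb E\,\mathsf C_s=\mathbb E(\mathsf S\mathsf C_s+\mathsf C_s\mathsf S-2\mathsf C_s\mathsf S\mathsf C_s).\tag{4.1}$$

First let $m$ be the law of a bounded random vector $\xi$, seen from $\xi$. Up to a constant, $\Phi(g)$ is then the mutual information $\mathcal I$ between $\xi$ and $g\xi+Z$. Let $\Sigma$ be the conditional covariance of $\xi$ given $g\xi+Z$, and let $\Pi=g^{\mathsf T}g$. By [GSV, PP],
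$$d\mathcal I=\tfrac12\,\mathbb E\operatorname{tr}(\Sigma\,d\Pi),\qquad d\,\mathbb E\Sigma=-\mathbb E(\Sigma\,d\Pi\,\Sigma).$$
Since $\mathsf C_s=g\Sigma g$ for $g=e^{s\mathsf S}$, these give (4.1).

In general, restrict $m$ to a large cube placed uniformly at random around $0$. By the Palm property, the result is a mixture of measures of the preceding kind. All moments of $\mathsf C_s$ are bounded by those of $|Z|^2$. So the integrated form of (4.1) passes to the limit as the cube grows.

Taking $\mathsf S=1$, dilation invariance gives $\mathbb E\,\mathsf C=\mathbb E\,\mathsf C^2$. Hence for every symmetric $\mathsf S$,
$$\frac{d^2}{ds^2}\Big|_{s=0}\Phi(e^{s\mathsf S})=2\,\mathbb E\operatorname{tr}(\mathsf S^2\mathsf C^2-\mathsf S\mathsf C\mathsf S\mathsf C)=\mathbb E\,\big\|[\mathsf S,\mathsf C]\big\|_{\mathrm{HS}}^2.\tag{4.2}$$

By $P$-invariance, $\Phi(gp)=\Phi(g)+\Phi(p)$ for $p\in P$, and $\Phi(a_s)=\chi s$. Also $\Phi$ is left invariant under rotations. The Iwasawa decomposition therefore gives
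$$\Phi(e^{s(\mathbf u+\bar{\mathbf u})})=\tfrac\chi2\log\cosh2s.$$
So (4.2) yields
$$\mathbb E\|[\mathbf a,\mathsf C]\|^2_{\mathrm{HS}}=0,\qquad\mathbb E\|[\mathbf u+\bar{\mathbf u},\mathsf C]\|^2_{\mathrm{HS}}=2\chi.$$
Thus $\chi\ge0$. If the law is $H$-invariant, then $\Phi$ is a homomorphism on $H$, so $\chi=0$.

Suppose that $\chi=0$. Then a.s. $\nabla^2\mathcal L_m(y)$ commutes with $\mathfrak h$ for all $y$. So the symmetric tensor $\mathsf R=\nabla^3\mathcal L_m(y)$ satisfies $\mathsf R(Ye_1,e_2,e_3)=\mathsf R(e_1,Y^{\mathsf T}e_2,e_3)$ for $Y\in\mathfrak h$.

Move the skew element $Y=\mathbf u-\bar{\mathbf u}$ through all three slots. This changes the sign three times, so $\mathsf R(Ye_1,e_2,e_3)=0$. The kernel of $\mathsf R$ is thus a submodule containing $YW$. The quotient is a trivial module, so the kernel is $W$.

Hence $\mathcal L_m$ is quadratic. It follows that $m$ is Haar measure on a submodule, multiplied by the exponential of a quadratic polynomial. The law of this polynomial, normalized to vanish at $0$, is dilation invariant. So the polynomial is zero. ∎

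## 5. Almost invariant measures do not concentrate

Partition $X$, up to a null set, into relatively compact open sets with null boundaries, each contained in a chart. We call their products *pieces*. For a tame sequence, all but an arbitrarily small mass lies in a compact subset of finitely many pieces.

Let $\nu_j$ be tame and let $p=(\zeta,\mathbf h,v)$. Take the $(\zeta,v)$-marginal of $\nu_j$ on the piece of $p$ and disintegrate it over $d\zeta$. This gives a measure $\sigma_p$ on $V$ of bounded mass. If $\sigma_p$ is absolutely continuous, let $\theta_j(p)$ be its density at $v$.

**Proposition 5.1.** *Let $\nu_j$ be tame, with all $\sigma_p$ absolutely continuous. Suppose that*
$$h\nu_j\ \text{ and }\ \nu_j\ \text{ are }(0,\infty)\text{-close for every }h\in\Delta H.\tag{$*$}$$
*Then $\theta_j$ is bounded in $\nu_j$-measure.*

We suppose that the conclusion fails. We will construct an $H$-invariant measure on the set of directions in which the density oscillates. The obstacle is the displacement along leaves allowed in $(*)$. It is removed in Sections 5.2 and 5.3.

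### 5.1. Stopping scales

For $B\ge1$, put
$$r_B(p)=\sup\{r-|v-v'|:\ r\ge0,\ v'\in V,\ \sigma_p(v'+V(r))\ge Br^D\}.$$
This function is $1$-Lipschitz in $v$. It satisfies $r_B\le CB^{-1/D}$ and $r_{B/2^D}\ge2r_B$.

For finite measures $\sigma,\sigma'$ on $V$, the Besicovitch covering theorem gives
$$\sigma\{v:\ \sigma'(v+V(r))>M\sigma(v+V(r))\text{ for some }r\}\le C\|\sigma'\|/M.\tag{5.1}$$
Consider the following four operations:

1. changing the charts and pieces;
2. applying a fixed element of $\mathbf H$;
3. passing to a $(0,\infty)$-close sequence;
4. restricting to a subset.

Chart changes are bi-Lipschitz in $v$. So by (5.1), each operation changes $\theta_j(p)$ by a factor bounded in measure. The same holds for the masses of all balls about $v$, up to a bounded change of radius. If $r'_B$ denotes the new radii, it follows that
$$r'_{B_j'}=o(r_{B_j})\quad\text{and}\quad r_{B_j'}=o(r'_{B_j})\quad\text{in measure, whenever }B_j\to\infty,\ \ B_j'/B_j\to\infty.\tag{5.2}$$

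Choose $M_j\to\infty$ such that $\nu_j\{\theta_j>M_j\}$ has a positive limit and $\nu_j\{M_j^{1/2}<\theta_j<M_j^2\}\to0$. By the comparison above, the restrictions of $\nu_j$ to $\{\theta_j>M_j\}$ still satisfy $(*)$. We may therefore assume that the $\nu_j$ are probability measures and that $\theta_j\to\infty$ in measure.

Take a randomly shifted dyadic grid on $V$. Let $Q$ be the largest cube containing $v$ with $\operatorname{diam}Q\le\inf_Qr_B$. The *cell of level $B$* of $p$ consists of the points in the piece of $p$ with the same $\zeta$ and the same $Q$. Points with $r_B=0$ have mass $o(1)$ for the levels used below, and we ignore them.

The partitions $\mathcal Q_B$ into cells refine as $B$ grows. The side $\ell(Q)$ is comparable to $r_B(p)$, which does not depend on the grid. Hence
$$\sigma_p(Q)\le CB|Q|,\qquad\text{and }\operatorname{dist}(v,\partial Q)<\eta\,\ell(Q)\text{ with probability }O(\eta).\tag{5.3}$$

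### 5.2. Conditional measures along leaves

For a bounded continuous function $f$ of the leaf coordinate, $\|\mathbb E(f\mid\mathcal Q_B)\|_2$ is bounded and increases with $B$. Pass to a subsequence on which these norms converge for all integers $B$ and a dense set of $f$.

There is then a sequence $B_j^*\to\infty$, with $\theta_j/B_j^*\to\infty$ in measure, having the following property. The conditional law of $\mathbf h$ given $\mathcal Q_{B_j}$ is asymptotically the same for all $B_j\to\infty$ with $B_j=o(B_j^*)$. We call such levels *slow*.

Now form cells of a slow level after one of the operations 1–3, and intersect all cells with a common piece. By (5.2) and (5.3), outside mass $o(1)$, the new cell of $p$ contains an old cell of a higher slow level. It is also contained in an old cell of a lower slow level. Hence these operations do not change, asymptotically, the conditional law of the leaf coordinate near $p$.

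Fix a slow level $B_j$. Let $\mathfrak m_j(p)$ be the law of $\mathbf h(p')\mathbf h(p)^{-1}$, where $p'$ is drawn from $\nu_j$ conditioned on the cell of $p$. Let $\mathfrak m$ be a limit in law. This random measure on $\mathbf H$ has three properties.

**(M1)** It satisfies the analogue of (3.3), since $p$ and $p'$ are exchangeable.

**(M2)** For $h\in\Delta H$, the germs of $\mathfrak m$ and $h\mathfrak mh^{-1}$ at $1$, up to scalars, have the same law. This follows from $(*)$ and the invariance under operations 1–3.

**(M3)** Near $1$, it is invariant under small left translations by $\Delta H$. Indeed, such translations and the couplings in $(*)$ preserve cells.

### 5.3. The conditional measures are atomic modulo the diagonal

**Lemma 5.2.** *Almost surely, $\mathfrak m$ gives positive mass to every neighborhood of $1$ in $\Delta H$.*

*Proof.* Suppose that the opposite event has positive probability. It depends only on the germ of $\mathfrak m$, and it is conjugation invariant. Approximate it slowly by continuity sets, and restrict $\nu_j$ to the points for which $\mathfrak m_j(p)$ lies in those sets.

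The restrictions satisfy $(*)$. Their conditional measures on the same cells converge to the part of $\mathfrak m$ which charges no coset of $\Delta H$. Thus we may assume that (M1)–(M3) hold and that, near $1$, $\mathfrak m$ is a product. The factors are Haar measure on $\Delta H$ and a nonatomic measure $\mathfrak n$ in the coordinate $\log(g_1^{-1}g_2)\in\mathfrak h$.

*Step 1: the magnifications of $\mathfrak m$ are Lebesgue measure.* Magnify $\mathfrak m$ by $e^l$, with $l$ uniform in $[0,L]$, and let $L\to\infty$. Every limit is Palm, with law invariant under dilations and under $H$. By Lemma 4.1 and (M3), it is Haar measure on the diagonal $\Delta\mathfrak h$ or on $\mathfrak h\oplus\mathfrak h$.

Suppose that the first case has positive probability. In that case, almost all the $\mathfrak n$-mass of a large multiple of the $e^{-l}$-ball lies in a small multiple of it. Choose an $\mathfrak n$-random point of the ball; it is a.s. nonzero. The law of its direction changes by $o(1)$ if the ball is replaced by its image under a fixed $\operatorname{Ad}(h)$. Averaging and using (M2), we obtain a nonzero finite $H$-invariant measure on $\mathbb P(\mathfrak h)$. This is impossible.

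*Step 2: invariance under the first factor of $\mathbf H$.* Call a displacement of $v$ *negligible* if it is $o(r_B(p))$ in measure for every fixed $B$. By (5.1) and the Lipschitz property of $r_B$, this notion is unaffected by operations 1–4. It is also the same at both ends of a coupling.

Fix $t$ and $\epsilon>0$. By Step 1, there is $l$ with the following property for large $j$. Up to mass $\epsilon$, the measures $\nu_j$ and $(u_{te^{-l}},1)\nu_j$ can be coupled within cells, with leaf coordinates $\epsilon e^{-l}$-close.

Apply $a_{l/2}$, use $(*)$, and let $\epsilon\to0$. It follows that $\nu_j$ and $(u_t,1)\nu_j$ can be coupled, up to mass $o(1)$, with leaf displacement $o(1)$ and negligible displacement of $v$. Using $a_{-l/2}$ gives the same for $(\bar u_t,1)$. Hence it holds for all of $H\times1$.

*Step 3: contradiction with the spectral gap.* Convolve $\nu_j$ in the first coordinate with a probability density in $C_c(H)$. Multiply by a continuous cutoff in $w$ which is supported in one chart and retains mass at least $c$. Disintegrate over $z$ and project $w$ to its coordinate $v$.

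We obtain measures $\rho_z$ on $V$, depending on $j$. They have bounded mass, they satisfy $\int\rho_z\,d\mu(z)\le C\,dv$, and their densities tend to infinity in measure.

A further convolution with a small kernel changes these measures little, and it absorbs the $o(1)$ displacement of $z$. So by Step 2, for each $h\in H$, the measures $\rho_{hz}$ and $\rho_z$ can be coupled with negligible displacement, up to average mass $o(1)$. By (5.1), the displacement is also negligible for the radii $r_B$ of $\rho_z$.

Let $\mathcal M$ be the centered maximal operator on $V$. If $\mathcal M\rho_z(v_0)\le B/C$, then $r_B(v)\le|v-v_0|$ for every $v$. A negligible displacement then changes distances to $v_0$ by a factor $1+o(1)$. The uncoupled mass is controlled by the weak $(1,1)$ inequality. Hence $\mathcal M\rho_{hz}-\mathcal M\rho_z\to0$ in measure.

Fix a large $M$ and a continuous $\Theta:\mathbb R\to[0,1]$ which equals $0$ below $M$ and $1$ above $2M$. Put $f_j(z,v)=\Theta(\mathcal M\rho_z(v))$ and $\bar f_j=\int f_j\,d\mu(z)$. The functions $f_j$ are asymptotically $H$-invariant in $z$, so (F1) gives $\|f_j-\bar f_j\|_2\to0$. By the reverse weak type inequality [St], $\liminf\|f_j\|_2^2\ge c/M$.

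On the other hand, put $O_z=\{\mathcal M\rho_z>M\}$ and $O_z^+=\{\mathcal M\rho_z>M/C\}$. A point of $O_z\cap O_{z'}$ is the center of a ball of density greater than $M$ for each of $\rho_z$ and $\rho_{z'}$. If the ball for $\rho_{z'}$ is the smaller one, it lies in $O_z^+$, and symmetrically. The Vitali lemma gives
$$|O_z\cap O_{z'}|\le\frac CM\big(\rho_{z'}(O_z^+)+\rho_z(O_{z'}^+)\big).$$
Integrate over $z,z'$ and use $|O_z^+|\le C/M$. This yields $\|\bar f_j\|_2^2\le C/M^2$, a contradiction for large $M$. ∎

### 5.4. Proof of Proposition 5.1

Let $\phi$ be a probability density on $\mathbf H$ which is the square of a smooth compactly supported function. Let $\xi_j^\phi$ be the square root of the density of $\phi*\nu_j$.

Since $\theta_j\to\infty$, these unit vectors concentrate on sets of measure $o(1)$. By tameness, $\int\|\xi_j^\phi(z,\cdot)\|_1^2\,d\mu(z)\to0$. So compact operators in the variable $w$ send them to zero in norm. Along a subsequence they therefore have a microlocal defect measure $\mathfrak d^\phi$ in $w$ [Ge]. This is the probability measure on the cosphere bundle of $X$ such that $\langle\mathsf A\xi_j^\phi,\xi_j^\phi\rangle$ tends to the integral of the principal symbol, for every compactly supported pseudodifferential operator $\mathsf A$ of order zero.

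The derivatives of $\xi_j^\phi$ along $\mathfrak h$ are bounded in $L^2$. Hence $\mathfrak d^\phi$ is carried by the conormal directions of the $H$-orbits, and we regard it as a measure on $X\times\mathbb P(V^*)$. By $(*)$, we have $h\mathfrak d^\phi=\mathfrak d^{\phi^h}$, where $\phi^h$ is the conjugate of $\phi$ by $h\in\Delta H$.

We will show that $\mathfrak d^\phi$ converges as the support of $\phi$ shrinks to $1$, regardless of the shape of $\phi$. The limit is then $H$-invariant, and its projection to $\mathbb P(V^*)$ contradicts Furstenberg's lemma.

Fix a smooth cutoff $\varphi(w)$ supported in one set of our partition of $X$. Fix also a Fourier multiplier $\mathsf K$ in $v$ whose symbol is smooth, even and homogeneous of degree zero. The limits of $\langle\mathsf K\varphi\xi_j^\phi,\varphi\xi_j^\phi\rangle$ determine $\mathfrak d^\phi$.

Given $\epsilon>0$, cut the leaf coordinates $(\mathbf h_1,\mathbf h_1^{-1}\mathbf h_2)$ into small, randomly placed boxes $b$. By Lemma 5.2, outside mass $\epsilon$, the coordinate $\mathbf h_1^{-1}\mathbf h_2$ is asymptotically constant on each intersection of a box with a cell. By $(*)$, the coordinate $\mathbf h_1$ is asymptotically uniform in the box, even given $(\zeta,v)$.

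So if the support of $\phi$ is small enough, then up to an $L^2$ error which tends to zero with $\epsilon$,
$$\varphi\,\xi_j^\phi=c^\phi_{b,Q}(\mathbf h)\,f_{b,Q}(v)\quad\text{on }b\times Q,\qquad\int_b|c^\phi_{b,Q}|^2=1.\tag{5.4}$$
Here $\zeta$ is suppressed. The function $f_{b,Q}$ is the square root of the $v$-marginal density of $\varphi^2\nu_j$ on $b\times Q$, so it does not depend on $\phi$.

By (5.3), we may also assume that $f_{b,Q}$ vanishes within $\epsilon\ell(Q)$ of $\partial Q$ and wherever $\theta_j<B_j^*$. Its support then has measure $O(B_j/B_j^*)|Q|$. Hence, uniformly,
$$\|f_{b,Q}\|_1^2=o(|Q|)\,\|f_{b,Q}\|_2^2.\tag{5.5}$$

Fix $\zeta$ and $\mathbf h\in b$, and write $\xi_Q=c^\phi_{b,Q}(\mathbf h)f_{b,Q}$. We claim that
$$\sum_{Q\ne Q'}\langle\mathsf K\xi_Q,\xi_{Q'}\rangle=o\Big(\sum_Q\|\xi_Q\|_2^2\Big).$$
The left side is a bounded quadratic form on $L^2$. So by (5.5), we may subtract from each $\xi_Q$ its mean over the shrunken cube.

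Off the origin, the kernel of $\mathsf K$ has gradient $O(|v|^{-D-1})$. Hence the $(Q,Q')$ term is at most $C_\epsilon\|\xi_Q\|_1\|\xi_{Q'}\|_1\,\mathsf k(Q,Q')$, where
$$\mathsf k(Q,Q')=\frac{\min(\ell(Q),\ell(Q'))}{\big(\ell(Q)+\ell(Q')+\operatorname{dist}(Q,Q')\big)^{D+1}}.$$
The cubes are disjoint, so $\sum_{Q'}|Q'|\,\mathsf k(Q,Q')\le C$. The Schur test bounds the sum by $C_\epsilon\sum_Q\|\xi_Q\|_1^2/|Q|$, and (5.5) proves the claim.

Now integrate the diagonal terms over $\mathbf h$. By (5.4), the result is $\sum_{b,Q}\langle\mathsf Kf_{b,Q},f_{b,Q}\rangle$, which does not depend on $\phi$. Letting $\epsilon\to0$ gives the required convergence. ∎

## 6. Renormalization

We measure the transversal concentration of $\lambda_n$ by
$$i_n(k)(p)=Dk+\log\lambda_n^p(\mathrm e_{0,k}\mathbb B),\qquad I(n,k)=\int i_n(k)\,d\lambda_n.$$
By tameness, (F3) and Fubini's theorem, $i_n(0)$ is bounded in $L^1(\lambda_n)$. Clearly $i_n(k)\le Dk+i_n(0)$. By (3.4),
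$$|I(n,k)-I(n',k')|\le C(1+|n-n'|+|k-k'|),\qquad\int e^{i_n(k)-i_n(k')}\,d\lambda_n\le C\quad(k\le k').\tag{6.1}$$
In particular, $-C\le I(n,k)\le Dk+C$.

### 6.1. The concentration is unbounded

**Lemma 6.1.** *If $n\to\infty$ and $k\ge Dn$, then $i_n(k)\to\infty$ in $\lambda_n$-measure.*

*Proof.* Since $S$ is not loosely Kronecker, (F5) gives a partition $\mathcal P$ for which $d_R$ does not tend to zero. The function $Rd_R$ is subadditive along $S_t\times S_t$, so $d_R$ converges a.e. by Kingman's theorem. Moving one point along its orbit does not change the limit. The limit is therefore a constant $d_\infty>0$.

Put $R=e^{2n}$. It follows that
$$\mathcal E_n=\{(z,w):\ d_R(\pi(a_nz),\pi(a_nw))<d_\infty/2\}$$
has $\mu\times\mu$-measure $o(1)$.

Fix a large $l$. Let $p$ have law $\lambda_n$, and let $\tilde p=\mathrm e_{l,k+2}(\mathbf w)p$ with $\mathbf w$ uniform in $\mathbb B$. The element $a_n$ expands $V$ by at most $e^{qn}$. So after the reparametrization (3.2), each coordinate of $a_n\tilde p$ stays $O(e^{-l})$-close to that of $a_np$ for time $2R$.

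Apply Lusin's theorem to $\tau$ and $\mathcal P\circ\pi$, together with the ergodic theorem. With high probability, the images of corresponding coordinates in $Y$ are $d_R$-close. The two coordinates of $a_np$ have the same image. Also, $d_R$ is symmetric and satisfies the triangle inequality up to constant factors. Hence, for large $n$, we have $\tilde p\in\mathcal E_n$ with probability at least $1-\epsilon(l)$, where $\epsilon(l)\to0$.

The law of $\tilde p$ has density at most $C_le^{i_n(k)(p)}$ at $\tilde p$. So $\limsup\lambda_n\{i_n(k)\le M\}\le\epsilon(l)$ for every $M$. Now let $l\to\infty$. ∎

### 6.2. Monotonicity and the case of equality

**Lemma 6.2.** *Let $\mathsf I_j$ and $\mathsf J_j=[k_j,k_j']$ be intervals whose lengths and left endpoints tend to infinity. Let $\chi_j$ be the mean of $I(n+1,k)-I(n,k)$ over $\mathsf I_j\times\mathsf J_j$.*

*(a) We have $\liminf\chi_j\ge0$.*

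*(b) Suppose that $\chi_j\to0$ and $M_j\to\infty$, and let $E_{j,n}=\{i_n(k_j)\ge M_j\}$. Then the mean over $n\in\mathsf I_j$ of*
$$\int_{E_{j,n}}\big(i_n(k_j')-i_n(k_j)-D|\mathsf J_j|\big)\,d\lambda_n$$
*is $o(|\mathsf J_j|)$.*

*Proof.* Choose $(n,k,l)$ uniformly in $\mathsf I_j\times\mathsf J_j\times[L_j,2L_j]$, and then choose $p$ with law $\lambda_n$. Here $L_j\to\infty$ slowly, so that it is negligible compared with the lengths and endpoints of the intervals. By (3.1), we may also require that
$$u_t\lambda_n\ \text{ and }\ \lambda_n\ \text{ are }(l,\infty)\text{-close, uniformly for bounded }t.\tag{6.2}$$

Let $m$ be a limit in law of the $(l,k)$-magnification of $\lambda_n$ at $p$. It is Palm. Averaging over $l,k,n$ makes its law invariant under dilations of $W$, dilations of $V$, and $A$. By (6.2) and Lemma 3.1(a), its law is $U$-invariant. By (6.2) with $t=O(e^{-l})$ and Lemma 3.1(b), $m$ itself is invariant under translations along $(\mathbf u,\mathbf u,0)$.

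Define $i_n^l(k)$ like $i_n(k)$, with $\mathrm e_{l,k}$ in place of $\mathrm e_{0,k}$. By (3.4), the two differ by $O(l)$ in $L^1$, and the increments of $i_n^l(k)$ in $n$ and $k$ are uniformly integrable. The quantities in (a) and (b) telescope, so we may compute them with $i_n^l$.

Since $\lambda_{n+1}=a_{-1}\lambda_n$, the numbers $\chi_j$ tend along our subsequence to the number $\chi$ of Lemma 4.1. This proves (a).

Now suppose that $\chi=0$. Then $m$ is Haar measure on a submodule $W_0$, and $W_0\supseteq\Delta\mathfrak h$. By Poincaré recurrence in the Grassmannian, $W_0$ is invariant under dilations of $V$. Since $V$ is irreducible, either $W_0\supseteq V$ or $W_0\subseteq\mathfrak h\oplus\mathfrak h$.

Call $p$ *uniform* if its magnification is near a measure of the first kind. At most other points, $i_n^l(k+1)-i_n^l(k)=D+o(1)$. So (b) follows once we show that $p$ is uniform and lies in $E_{j,n}$ with probability $o(1)$.

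By Lemma 3.1(b), for most parameters, $\bar u_{te^{-l}}\lambda_n$ and $\lambda_n$ are $(l,k)$-close. Applying $a_{-l/2}$ shows that $\bar u_t\lambda_{n+l/2}$ and $\lambda_{n+l/2}$ are $(0,k-ql/2)$-close. These shifts of $n$ and $k$ are negligible, and $U$ and $\bar U$ generate $H$. So for most $(n,k)$, the measures $h\lambda_n$ and $\lambda_n$ are $(0,k)$-close for every $h\in H$.

This last statement does not involve $l$. Replacing $L_j$ by a slower sequence, we may assume that these measures are $(l,k)$-close. Everything above remains true for the new sequence.

Suppose that the assertion fails. For each $j$, choose parameters $(n,k,l)$ with all the preceding properties, such that the uniform points of $E_{j,n}$ have mass at least $c$. Let $\nu_j^0$ be the restriction of $\lambda_n$ to the set of all uniform points.

By Lemma 3.1(a), $h\nu_j^0$ and $\nu_j^0$ are $(l,k)$-close. Being uniform is asymptotically constant on rescaled boxes, so $\nu_j^0$ has the same magnifications as $\lambda_n$. By Lemma 3.1(b), $\nu_j^0$ is $(l,k)$-close to each of its translates by $(1,\exp(e^{-k}v))$.

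Let $\nu_j$ be the average of these translates over $v\in V(1)$. Averaging over an ellipsoid in $V$ turns $(l,k)$-closeness into $(0,\infty)$-closeness. The averages over two fixed ellipsoids are close to each other, because both are close to the iterated average. Hence $\nu_j$ satisfies the hypotheses of Proposition 5.1.

By (3.4), the density $\theta_j$ at a random translate of $p$ is at least $e^{i_n(k)(p)}$, up to a factor bounded in measure. By (6.1), this tends to infinity in measure on $E_{j,n}$. This contradicts Proposition 5.1. ∎

### 6.3. Collisions inside fibers

**Proposition 6.3.** *We have $\lambda\{x'\in P\exp(V_0)x\}>0$.*

*Proof.* By (6.1), along a sequence $N\to\infty$, the functions $I(sN,yN)/N$ converge locally uniformly to a Lipschitz function $I_\infty(s,y)$. By Lemma 6.2(a), it is nondecreasing in $s$.

The function $I_\infty$ is not identically zero. Otherwise Lemma 6.2(b) would apply on $[N,2N]\times[2DN,3DN]$, and together with Lemma 6.1 it would give slope $D$ in $y$. So there are $y_0,c>0$ with $I_\infty(s,y_0)\ge c$ for all large $s$.

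Let $y\to\infty$, and take $N=N(y)$ large in our sequence. Put
$$\mathsf I=[y^2N,2y^2N],\qquad\mathsf J=[y_0N,yN],\qquad k=yN.$$
The mean in Lemma 6.2(a) is $O(1/y)$, so part (b) applies.

For $n\in\mathsf I$ we have $I(n,y_0N)\ge cN/2$. Hence $E_n=\{i_n(y_0N)\ge cN/4\}$ has measure bounded below. Part (b) gives $n$ with $\int_{E_n}(Dk-i_n(k))\,d\lambda_n\le o(k)$. Therefore
$$\lambda_n^p(\mathrm e_{0,k}\mathbb B)\ge e^{-o(k)}\quad\text{with probability bounded below.}$$

Partition a large compact subset of $X$ into sets $\mathcal C$ of small fixed size along $H$ and of size $e^{-k}$ transversally. Write $\lambda_{n,z}$ for the fiber of $\lambda_n$ over $z$. The Cauchy–Schwarz inequality and the $H$-invariance of $\mu$ give
$$\int\sum_{\mathcal C}\lambda_{n,z}(\mathcal C)^2\,d\mu(z)\ge e^{-o(k)}.$$
By the definition of $\lambda$, two independent samples from $\lambda_{n,z}$ have joint law at most $C\lambda_n$. So a $\lambda$-random pair has an $(n,k-C)$-collision with probability at least $e^{-o(k)}$. Corollary 3.4 finishes the proof. ∎

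## 7. Proof of Theorem 1.2

### 7.1. The fibers are finite

**Lemma 7.1.** *For $\lambda$-a.e. pair, $x'\in P\exp(V_0)x$ implies $x'=x$.*

*Proof.* For $1\ne\gamma\in\Gamma$, the elements $g$ for which $g\gamma g^{-1}$ normalizes $U$ form a proper subvariety. So the group $P\exp(V_0)$ acts freely on a conull set.

Write $x'=u_ba_s\exp(v)x$. The flow $T_t$ fixes $s$ and $v$, and it replaces $b$ by $b+\alpha(t)-e^{2s}t$. Recurrence and (3.1) give $s=0$.

The subprobability law of $v$ given $x$ is flow invariant, hence a.e. constant. Replacing $x$ by $x'$ translates this law by $-v$, because the two points have the same fiber measure. A nonzero finite measure on a line has no nonzero period, so $v=0$. Finally, $\pi(u_bx)=\pi(x)$ forces $b=0$, since $S$ is aperiodic. ∎

By Proposition 6.3 and Lemma 7.1, $\lambda$ charges the diagonal. So the fiber measures have atoms. By ergodicity, they are uniform on sets $\psi(x)\ni x$ of a fixed finite size $d$.

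### 7.2. Convergence of the renormalized fibers

Put $\psi_n(z)=a_{-n}\psi(a_nz)$. Call $h\exp(v)$ *$n$-small* if $|v|=O(e^{-n/5})$ and $h\to1$ as $n\to\infty$, uniformly in the points considered.

**Lemma 7.2.** *There are a neighborhood $\mathcal O$ of $1$ in $H$ and a set $K\subset X$ of positive measure with the following property. If $n$ is large, $h\in\mathcal O$ and $a_nz,\ a_nhz\in K$, then every point of $h\psi_n(z)$ is carried into $\psi_n(hz)$ by an $n$-small element.*

*Proof.* Start the sequence $(n_i,k_i)$ at $n_0=0$. Take $k_0$ so large that $\sum_i\mathsf T_i^{-1/10}$ and the measure of $\mathcal N=\bigcup_ia_{n_i}\mathcal N_{k_i}$ are both much smaller than $1/d$.

Let $K_0$ be a compact set of measure greater than $0.99$ on which $\psi$ is continuous. Choose $K$ so that the following converge uniformly for $x\in K$ and $x'\in\psi(x)$: the ergodic averages of $\mathbf 1_{K_0}$ at $x$, those of $\mathbf 1_{\mathcal N}$ at $x'$, and the ratio (3.1).

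Let $R=e^{2n}$, $x=a_nz$, $\tilde x=a_nhz$ and $x'\in\psi(x)$. If $\mathcal O$ is small, then by (3.2) the points $u_{Rt}x$ and $u_{Rm_h(t)}\tilde x$ are close for all $t\in[0,1]$. Both lie in $K_0$ for at least $90\%$ of these $t$. So for some $\tilde x'\in\psi(\tilde x)$, the pair
$$\big(u_{\alpha(Rt)}x',\ u_{\tilde\alpha(Rm_h(t))}\tilde x'\big),\qquad\tilde\alpha=\alpha(\tilde x,\tilde x',\cdot),$$
has a $(0,k_0)$-collision for a set of $t$ of measure at least $0.9/d$.

Discard the times at which the first point lies in $\mathcal N$. Apply Lemma 3.3(b) repeatedly, until the first $i$ with $\mathsf T_ie^{2n_i}\ge R$. A set of $t$ of measure at least $1/(2d)$ survives. By Lemma 3.3(a), all the surviving collisions come from a single relation
$$a_{-n}\tilde x'=h'\exp(v)\,a_{-n}x'.$$
We have $n_i\le n\le n_i+\kappa k_i/2$ and $k_i\ge\frac25n_i$. For small $\kappa$, this gives $|v|\le e^{-n/5}$.

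At the surviving times, $u_{m_h(t)+o(1)}\,h'\,u_{-t+o(1)}\in A\bar U$. Three separated values of $t$ determine a Möbius function, and the sign of the lower right entry determines its lift to $H$. So $h'h^{-1}\to1$. ∎

Fix a symmetric neighborhood $\mathcal O'$ of $1$ and a small $s$ with $1/s\in\mathbb N$, such that $a_s\mathcal O'^3$ and $\mathcal O'^3$ lie in $\mathcal O$. From now on, $n,n'\in s\mathbb N$.

Apply Corollary 3.4 to $\lambda$ off the diagonal, as Lemma 7.1 allows. By this, Lemma 3.2 and the Borel–Cantelli lemma, we may shrink $K$ so that
$$\text{for }x\in K\text{ and large }n,\text{ the only }(n,n/10)\text{-collision between points of }\psi(x)\text{ is }g=1.\tag{7.1}$$

By (F2), for a.e. $z$ and all large $n$, there is $h_n\in\mathcal O'$ with $a_nh_nz\in K$. Choose it measurably, with $h_n=1$ when possible, and put
$$\Psi_n(z)=h_n^{-1}\psi_n(h_nz).$$
Note that $\Psi_{n+s}(z)=(a_sh_{n+s})^{-1}\psi_n(a_sh_{n+s}z)$. So Lemma 7.2 gives maps
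$$\Psi_n(z)\to\Psi_{n+s}(z),\qquad h\Psi_n(z)\to\Psi_n(hz)\quad(h\in\mathcal O'),$$
which move points by $n$-small elements. By (7.1), these maps are bijections and the elements are unique. Also by (7.1), the products around the squares formed by the two kinds of maps are trivial.

For $n'\ge n$ and $w\in\Psi_n(z)$, let $g_{n,n'}(z,w)\in G$ be the product of the successive elements carrying $w$ into $\Psi_{n'}(z)$. Replacing $z$ by $hz$ changes it into $\epsilon'h\,g_{n,n'}h^{-1}\epsilon$, where $\epsilon,\epsilon'\to1$ uniformly in $n'$.

So every limit law of $g_{n,n'}$ on $G\cup\{\infty\}$, as $n\to\infty$, is invariant under conjugation by $H$. By recurrence under $U$ and $\bar U$, it is carried by $\infty$ and the centralizer of $H$. This centralizer is discrete.

Consider the event that all $d$ elements $g_{n,n'}(z,\cdot)$ lie in a small fixed neighborhood of $1$. By the above, it is asymptotically $H$-invariant. By (F1), its probability is near $0$ or near $1$, uniformly in $n'\ge n$. This probability is near $1$ for $n'=n$, and it changes by $o(1)$ when $n'$ increases by $s$. So it stays near $1$.

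Hence $g_{n,n'}\to1$ in measure. Thus $\Psi_n$ converges in measure to an $H$-equivariant map $\Psi$ from $X$ to unordered $d$-tuples of points of $X$.

### 7.3. Removing the time change

Let $\lambda'$ be one of the finitely many ergodic components of $\lambda$. Adjoin a uniformly chosen point $x''\in\Psi(x)$, moving by $u_t$.

On $a_{-n}K$ we have $\psi_n=\Psi_n$, and $\Psi$ commutes with $a_n$. So for each fixed $k$, the pair $(x',x'')$ has an $(n,k)$-collision with probability at least $\mu(K)/d-o(1)$ as $n\to\infty$.

By Corollary 3.4, we have $x''=u_ba_{s'}\exp(v)x'$ with $v\in V_0$ on an invariant set of positive measure. As in Lemma 7.1, $s'=0$, and $b$ increases by $t-\alpha(t)$ in time $t$. Averaging $b$ over the admissible points $x''$ shows that $\alpha(t)-t$ is a coboundary over $\lambda'$. Hence it is a coboundary over $\lambda$.

Now average over $x'\in\psi(x)$. We obtain a measurable function $\sigma$ such that
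$$\frac1d\sum_{x'\in\psi(x)}\alpha(x,x',t)=t-\sigma(u_tx)+\sigma(x).$$
The left side equals $\int_0^{\omega(x,t)}\bar\tau(S_r\pi(x))\,dr$, where
$$\bar\tau(y)=\frac1d\sum_{\pi(x')=y}\frac1{\tau(x')}.$$

Let $S'$ be the time change of $S$ by $\bar\tau$. Then $\pi'(x)=S'_{\sigma(x)}\pi(x)$ satisfies $\pi'(u_tx)=S_t'\pi'(x)$. By the ergodic theorem, it carries $\mu$ to the invariant measure of $S'$. Like $\pi$, it is $d$-to-one.

Finally, by Witte's theorem [Wi], every factor map of an ergodic unipotent flow is isomorphic to a projection $G/\Gamma\to F\backslash G/\Lambda$. Here $\Lambda\supseteq\Gamma$ is a closed subgroup and $F$ is a compact group of affine maps commuting with the flow. Since the fibers of $\pi'$ are finite, $\Lambda$ is a lattice and $F$ is finite. ∎
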